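\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\floor}[1]{\left\lfloor{#1}\right\rfloor}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tw}{tw}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The rotation sets of minimal torus homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

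\begin{abstract}
We determine the rotation sets of minimal homeomorphisms of the
two-torus homotopic to the identity. They are exactly the points and
segments that lie in a line of irrational slope without rational
points. In particular, every such segment gives an area-preserving
counterexample to the Franks--Misiurewicz conjecture. We also locate,
up to a logarithmic factor, the arithmetic threshold beyond which these
examples cannot be Lipschitz. Below the threshold, all segments of the
line are realized by minimal bi-Lipschitz maps. If the line fails the
Brjuno condition, a segment realized by such a map, for instance by a
minimal diffeomorphism, must end at one of at most two points
determined by the line.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the
identity, and let $f\colon\R^2\to\R^2$ be a lift of $F$. Following
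Misiurewicz and Ziemian \cite{MZ}, the \emph{rotation set} $\rho(f)$
consists of all limits
\[
  \lim_{i\to\infty}\frac{f^{n_i}(z_i)-z_i}{n_i},
  \qquad z_i\in\R^2,\quad n_i\to\infty .
\]
It is compact and convex, and a basic problem is to decide which
compact convex sets occur.

Franks and Misiurewicz \cite{FM} conjectured that a nondegenerate
segment occurs only if it has rational slope and contains rational
points, or has irrational slope and a rational endpoint. Kocsard and
Koropecki studied one of the cases excluded by the conjecture, that of
a segment of irrational slope without rational points. They showed
that $F$ then has essential simple closed curves with arbitrarily many
disjoint iterates, and noted that no such map was known
\cite[Theorem 4.1]{KK}. Later, Le Calvez and Tal \cite{LT} ruled out
segments of irrational slope with a rational point other than an
endpoint. In 2014 Avila announced a counterexample to the conjecture:
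a minimal smooth diffeomorphism whose rotation set is a segment of
irrational slope without rational points. His construction is
unpublished; see \cite{Ko,KPS,PS} for accounts of the announcement.

Call a straight line \emph{nonresonant} if it has irrational slope and
contains no point of $\Q^2$. Equivalently, it has the form
\[
  \Lambda=\{(x,y):y=\alpha+\omega x\},\qquad
  1,\alpha,\omega\ \text{linearly independent over }\Q .
\]
Using a theorem of Koropecki, Passeggi and Sambarino \cite{KPS},
Kocsard showed that minimal counterexamples can only occur in these
lines.

\begin{theorem}[Kocsard {\cite[Theorems A and C]{Ko}}]\label{th:kocsard}
If $F$ is minimal and $\rho(f)$ is not a point, then $\rho(f)$ is a
segment in a nonresonant line $\Lambda$. Moreover, the distance from
$f^n(z)-z$ to $n\Lambda$ is bounded uniformly in $z\in\R^2$ and
$n\ge1$.
\end{theorem}

This leaves the question of which of these segments occur. Our first
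result is that all of them do, whatever the arithmetic of the line and
of the endpoints.

\begin{theoremA}
A nonempty compact convex subset of $\R^2$ is the rotation set of a
lift of a minimal homeomorphism of $\T^2$ homotopic to the identity if
and only if it is contained in a nonresonant line. The homeomorphism
can be chosen to preserve area.
\end{theoremA}

The corresponding statement for diffeomorphisms is false. To describe
the obstruction, write $\norm{\cdot}_\T$ for the distance to $\Z$, and
put
\[
  \delta_\Lambda(N)=\min\bigl\{\norm{m\alpha+k\omega}_\T:
  (m,k)\in\Z^2,\ 0<\max(\abs m,\abs k)\le N\bigr\}.
\]
We say that $\Lambda$ is a \emph{Brjuno line} if
$\sum_{k\ge0}2^{-k}\log\bigl(1/\delta_\Lambda(2^k)\bigr)<\infty$.

\begin{theoremB}
Let $\Lambda$ be a nonresonant line.
\begin{enumerate}
\item If $\log(1/\delta_\Lambda(N))=O\bigl(N/(\log N)^{20}\bigr)$,
  then every compact segment in $\Lambda$ is the rotation set of a
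  lift of a minimal bi-Lipschitz homeomorphism.
\item If $\Lambda$ is not a Brjuno line, there is a set
  $E\subset\Lambda$ of at most two points with the following
  property. Every nondegenerate segment in $\Lambda$ which is the
  rotation set of a lift of a minimal bi-Lipschitz homeomorphism has
  an endpoint in $E$.
\end{enumerate}
\end{theoremB}

The second part applies as soon as $\log(1/\delta_\Lambda(N))$ is not
$o(N)$, so the two parts are separated by a logarithmic factor at
most. It applies in particular to a Baire-generic line. For such a
line, almost none of the segments given by Theorem A can be realized
by a minimal $C^1$ diffeomorphism. The closest earlier result is due to
Kwapisz \cite{Kw}, who excluded certain segments for diffeomorphisms by
quasiconformal methods. Rigidity under a non-Brjuno hypothesis is also
known for pseudo-rotations of the disk \cite{AFLXZ}.

Our examples permute the leaves of the linear foliation of slope
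$\omega$. If the leaves were circles permuted by an irrational
rotation, all orbits would have the same speed along them, by a theorem
of Herman \cite{He}. When $\Lambda$ is nonresonant there is room to
place long slow barriers, very far from each other, in a fast
background. We shape the barriers so that a tiny push lets an orbit
cross them quickly. The push then decides whether all orbits are slow
or all are fast, and we repeat the construction with smaller and
smaller pushes. Sparse obstacles of two kinds at growing scales appear
in Ziliotto's counterexample to stochastic homogenization \cite{Zi}.
Our barriers are placed by a marker argument in the manner of Krieger
\cite{Kr}, and combined by taking minima, as with the wedge of
\cite{KK}.

For the obstruction, we use linking numbers to show that a slow and a
fast orbit at almost the same height usually cannot pass each other
unless one of them loses its typical speed for a long time. Linking
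arguments were used for closed leaves in \cite{KPS}. Each near
resonance forces many such passages, and the ergodic theorem limits
their total cost. The Brjuno series is the sum of these costs.

Our results do not address the rational slope case of the conjecture
for non-minimal maps. They also leave the following question.

\begin{question}
Does Theorem B(2) hold without minimality? Can the minimal maps of
Theorem B(1) be chosen of class $C^1$?
\end{question}

\section{Notation and preliminaries}

We write $\pi\colon\R^2\to\T^2$ for the projection and $\pr_1$ for the
first coordinate. Torus homeomorphisms are homotopic to the identity
unless otherwise stated. Functions on $\T^2$ are identified with
periodic functions on $\R^2$, and $\norm\varphi$ is the uniform norm. A
nonresonant line $\Lambda=\{y=\alpha+\omega x\}$ is fixed throughout.

\subsection{The rotation set.}\label{sec:facts}
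We use the following standard facts.
\begin{itemize}
\item The rotation set is unchanged under conjugacy by a homeomorphism
  homotopic to the identity \cite[\S2.1]{KK}.
\item Each extremal point of $\rho(f)$ equals
  $\int(f-\mathrm{id})\,d\mu$ for some ergodic invariant probability
  $\mu$ \cite{MZ}. If some extremal point is rational, then $F$ has a
  periodic orbit \cite{Fr}.
\item Over a minimal homeomorphism $F$, a continuous function with
  bounded Birkhoff sums has the form $g\circ F-g$ with $g$ continuous
  \cite{GH}.
\item A nonatomic probability of full support on $\T^2$ is sent to
  Lebesgue measure by some homeomorphism \cite{OU}. Composing with a
  linear automorphism makes it homotopic to the identity.
\end{itemize}

\subsection{Maps along a linear foliation.}
For a continuous function $\varphi\colon\T^2\to\R$, let
\[
  f_\varphi(z)=z+(0,\alpha)+\varphi(z)\,(1,\omega).
\]
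Let $X=\R\times\Z\times\R$, whose coordinates $(t,j,x)$ we call
\emph{height}, \emph{time} and \emph{position}. The map
\[
  P\colon X\to\T^2,\qquad P(t,j,x)=\pi(x,\,t+j\alpha+\omega x)
\]
is a surjective homomorphism with discrete kernel $\Gamma$, and it
identifies $X/\Gamma$ with $\T^2$. The \emph{leaf maps} of $\varphi$
are
\[
  \Phi_{t,j}(x)=x+\varphi(P(t,j,x)).
\]
A \emph{path} of $\varphi$ at height $t$ is a sequence $(x_j)_{j\ge0}$
with $x_{j+1}=\Phi_{t,j}(x_j)$. Since $\Phi_{t,j}=\Phi_{t+j\alpha,0}$,
a tail of a path is again a path.

If all leaf maps are increasing homeomorphisms of $\R$, then
$f_\varphi$ lifts a torus homeomorphism $F_\varphi$. Its forward orbits
are the sequences $P(t,j,x_j)$, where $(x_j)$ is a path at height $t$.
We have $\rho(f_\varphi)\subset\Lambda$, and $\pr_1\rho(f_\varphi)$ is
the set of limits of quotients $(x_m-x_0)/m$ with $m\to\infty$.
Moreover, a sequence with $x_{j+1}\ge\Phi_{t,j}(x_j)$ advances at least
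as much as the path with the same initial point.

\begin{definition}
For $K\ge1$, let $\sigma_K(u)=\max(Ku,u/K)$. We say that $\varphi$ is
\emph{$(K,J)$-regular} if, for all values of the variables,
\begin{equation}\label{eq:regular}
  \Phi_{t+s,j}(x+u)\le\Phi_{t,j}(x)+\sigma_K(u)+J\abs s .
\end{equation}
\end{definition}

This means that the leaf maps are increasing and $K$-bi-Lipschitz, and
depend on the height in a $J$-Lipschitz way. In this case $f_\varphi$
is bi-Lipschitz. Note that $\sigma_K$ is subadditive and increases with
$K$, and that \eqref{eq:regular} is preserved by taking minima.

\begin{remark}\label{rem:symmetry}
Conjugating by $z\mapsto-z$ replaces $\alpha$ by $-\alpha$,
$\varphi(z)$ by $-\varphi(-z)$, and each path $(x_j)$ by $(-x_j)$. It
changes neither $\delta_\Lambda$ nor the regularity constants.
\end{remark}

\subsection{Markers.}
Given $c\in\R$, consider the boxes
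\[
  Q(h,L,R)=\{(t,j,x)\in X:\abs t\le h,\ \abs j\le L,\ \abs{x-cj}\le R\}.
\]

\begin{lemma}\label{lem:markers}
Let $A,\Delta,L$ be positive integers, let $R=1000A\Delta$, and suppose
that $0<2Ah<\delta_\Lambda\bigl(5(1+\abs c)L+R\bigr)$. Then there is a
finite union $Z$ of cosets of $\Gamma$ such that
\begin{enumerate}
\item $Z+Q(h,L,R)=X$;
\item no two distinct points of $Z$ differ by an element of
  $Q(2Ah,5L,\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\Gamma$ are the triples $(p-m\alpha-k\omega,m,k)$ with
$p,m,k\in\Z$. By hypothesis, $\Gamma$ meets $Q_1=Q(2Ah,5L,R)$ only at
the origin. Let $Z_0$ be a maximal union of cosets in which no two
distinct points differ by an element of $Q_0=Q(h,L,R/2)$. It is a
finite union because $X/\Gamma$ is compact, and $Z_0+Q_0=X$ by
maximality. The box $Q_1$ can be cut into $160A$ pieces so that two
points of the same piece differ by an element of $Q_0$. Hence each
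translate of $Q_1$ contains at most $160A$ points of $Z_0$.

Now move the cosets one after another, each by a vector $(0,0,u)$ with
$0\le u\le R/2$. Fix a point of the coset being moved. At most $160A$
points already moved can violate (2) together with it, and each of them
forbids an interval of values of $u$ of length $2\Delta$. Since
$320A\Delta<R/2$, some value is allowed. The resulting set satisfies
(1) and (2).
\end{proof}

\section{Realizing segments}

In this section we prove Theorem A and the first part of Theorem B.
Fix $a\le b$. The letter $C$ denotes constants that depend only on
$a$, $b$ and $\omega$, and $B$ is an integer which is large compared
with them. For $n\ge1$ put
\[
  a_n=a-\frac1n,\qquad b_n=b+\frac1n,\qquad
  \theta_n=\frac1{n(n+1)},\qquad A_n=2592\,\theta_n^{-2}+1 .
\]
Starting from $S_1=1$ and $\eps_1=1+(b-a)/2$, define
\[
  T_n=Bn^3S_n,\qquad \eps_{n+1}=e^{-T_n},\qquad
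  S_{n+1}=B^4n^9S_n,\qquad N_n=Bn^2S_{n+1}.
\]
The construction is contained in the next proposition, which we prove
after deducing the theorems from it.

\begin{proposition}\label{pro:main}
If $B$ is large enough, there are continuous functions $\varphi_n$ on
$\T^2$, numbers $J_n\ge1$ and numbers $\eta_n\to0$ with the following
properties.
\begin{enumerate}
\item $\varphi_n$ is $(3-1/n,J_n)$-regular, and
  $\norm{\varphi_{n+1}-\varphi_n}\le504\,n^2\eps_n$.
\item For all $m\ge0$, the paths of $\varphi_n-\eps_n$ satisfy
  $x_m-x_0\le a_nm+S_n$, and the paths of $\varphi_n+\eps_n$ satisfy
  $x_m-x_0\ge b_nm-S_n$.
\item Let $(x_j)$ be a path at height $t$ of a continuous function
  $\varphi$ with $\norm{\varphi-\varphi_{n+1}}\le\eps_{n+1}^{1/2}$.
  Then the points $P(t,j,x_j)$ are $\eta_n$-dense in $\T^2$. For all
  $m\ge0$, we have $x_m-x_0\ge a_nm-S_{n+1}$ if $n$ is odd, and
  $x_m-x_0\le b_nm+S_{n+1}$ if $n$ is even.
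\item $J_{n+1}=(1+\theta_n)\max\{J_n,\ 3A_n\eps_n/\delta_\Lambda(N_n)\}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem A.}
Suppose that $F$ is minimal. If $\rho(f)$ is not a point, it lies in a
nonresonant line by Theorem \ref{th:kocsard}. If it is a point, this
point is not rational, since $F$ has no periodic orbit. All but
countably many lines through it are then nonresonant.

Conversely, consider the subset of $\Lambda$ lying over $[a,b]$. By
(1), the functions $\varphi_n$ converge uniformly to a function
$\varphi$ whose leaf maps are increasing and $3$-bi-Lipschitz. So
$F_\varphi$ is a homeomorphism. For all large $n$ we have
$\norm{\varphi-\varphi_{n+1}}\le\eps_{n+1}^{1/2}$. Thus (3) shows that
$F_\varphi$ is minimal and that $\pr_1\rho(f_\varphi)\subset[a,b]$.

Fix $m\ge1$. Some path of $\varphi_n+\eps_n$ has $x_m-x_0\ge bm$, for
otherwise $x_{km}-x_0\le bkm$ for all $k$ and all paths, contrary to
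(2). Letting $n\to\infty$ and using the compactness of $\T^2$, we get a
path of $\varphi$ with $x_m-x_0\ge bm$. Hence
$b\in\pr_1\rho(f_\varphi)$, and the same argument applies to $a$. By
convexity, $\pr_1\rho(f_\varphi)=[a,b]$.

Finally, any invariant probability of a minimal torus homeomorphism is
nonatomic and has full support. By \S\ref{sec:facts}, a conjugate of
$F_\varphi$ preserves area and has the same rotation set.\qed

\subsection{Proof of Theorem B(1).}
We have $N_n\le B^9n^{20}S_{n-1}$ and $\log N_n\ge n$. The hypothesis
therefore gives $\log(1/\delta_\Lambda(N_n))=O(S_{n-1})$, whereas
$\log(1/\eps_n)=B(n-1)^3S_{n-1}$. So
$A_n\eps_n/\delta_\Lambda(N_n)\to0$. By (4),
$J_{n+1}=(1+\theta_n)J_n$ for large $n$, and hence $J=\sup J_n$ is
finite. The limit $\varphi$ above is then $(3,J)$-regular, so
$F_\varphi$ is bi-Lipschitz.\qed

\subsection{Proof of Proposition \ref{pro:main}.}
We start with $\varphi_1=(a+b)/2$ and $J_1=1$. Suppose that
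$\varphi_1,\dots,\varphi_n$ have been constructed. We carry out the
step for odd $n$; the step for even $n$ is its mirror image under
Remark \ref{rem:symmetry}. Since $\sum k^2\eps_k\le C$, all the paths
considered below have steps of size at most $C$.

Write $\eps,\theta,A,S,T$ for $\eps_n,\theta_n,A_n,S_n,T_n$, and let
$\Phi_{t,j}$ be the leaf maps of $\varphi_n$. Put
\begin{gather*}
  K=3-\frac1n,\qquad J=\max\{J_n,\ 3A\eps/\delta_\Lambda(N_n)\},\qquad
  h=\frac\eps J,\qquad r=\frac{36\eps}\theta,\\
  c=a_n+\frac\theta2,\qquad \Delta=B^2n^5S,\qquad R=1000A\Delta,\qquad
  L=n^2S_{n+1}.
\end{gather*}
Note that $S\ge n$, $e^{-S}\le\eps$, $r\le A\eps\le C$ and
$R\le S_{n+1}/B$. The choice of $J$ ensures that Lemma
\ref{lem:markers} applies. Let $Z$ be the set it provides.

\subsubsection{The barriers.}
Let $(t_*,j_*,x_*)\in Z$. Its \emph{axis} is the line
$j\mapsto x_*+c(j-j_*)$, and its \emph{lifespan} is the set of times
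$j$ with $\abs{j-j_*}\le2L$. We attach to it a sequence
$(y_j)_{j\ge j_*-2L}$, called a \emph{barrier}, such that
\begin{equation}\label{eq:pseudo}
  \abs{y_{j+1}-\Phi_{t_*,j}(y_j)}\le\eps .
\end{equation}

The positions that such a sequence can reach from $y$ in $m$ steps form
an interval. By (2), this interval contains $y+[a_nm+S,\,b_nm-S]$. For
$m_*=12n^2S$ we have $\theta m_*/2\ge S+2n$. So in $m_*$ steps we can
go from any position within $n$ of the axis to any prescribed position
within $n$ of the axis.

Fix once and for all a dense sequence $p_1,p_2,\dots$ in $\T^2$. Since
$\omega$ is irrational, there are $\eta_n'\to0$ such that
$\{p_1,\dots,p_n\}$ and all the sets
$\{\pi(z+u(1,\omega)):\abs u\le n\}$ are $\eta_n'$-dense. We choose the
barrier so that, every $m_*$ steps, it is within $n$ of its axis and
$P(t_*,j,y_j)$ is within $\eta_n'$ of the next of the points
$p_1,\dots,p_n$, taken cyclically. Then:
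\begin{itemize}
\item the barrier stays within $W=Cn^2S$ of its axis;
\item any $nm_*$ consecutive points $P(t_*,j,y_j)$ are
  $2\eta_n'$-dense in $\T^2$.
\end{itemize}
We make this choice for one point of each coset in $Z$, and translate
by $\Gamma$. As $B$ is large, $W+A\eps\le\Delta/4$.

\subsubsection{The new function.}
For each barrier put $d(t)=\max(0,J\abs{t-t_*}-\eps)$, which vanishes
exactly when $\abs{t-t_*}\le h$. For $j$ in its lifespan, define its
\emph{cap}
\[
  \kappa_{t,j}(x)=y_{j+1}+\sigma_{K+\theta}(x-y_j)+(1+\theta)\,d(t).
\]
By \eqref{eq:regular} and \eqref{eq:pseudo},
$\Phi_{t,j}(x)\le y_{j+1}+2\eps+\sigma_K(x-y_j)+d(t)$. Since
$\sigma_{K+\theta}(u)-\sigma_K(u)\ge\theta\abs u/9$, we get
\begin{equation}\label{eq:cap}
  \kappa_{t,j}(x)\ge\Phi_{t,j}(x)-2\eps
  +\frac\theta9\bigl(\abs{x-y_j}+d(t)\bigr).
\end{equation}
In particular $\kappa_{t,j}(x)\ge\Phi_{t,j}(x)+7r$, unless
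\begin{equation}\label{eq:near}
  \abs{x-y_j}+d(t)<72r/\theta=(A-1)\eps .
\end{equation}
When \eqref{eq:near} holds, $\abs{t-t_*}\le Ah$ and $x$ is within
$\Delta/4$ of the axis. By Lemma \ref{lem:markers}(2), at any point
$(t,j,x)$ it holds for at most one barrier whose lifespan contains $j$.

Let $\Psi_{t,j}(x)$ be the minimum of $\Phi_{t,j}(x)+7r$ and of all the
caps defined at time $j$. The function $\Psi_{t,j}(x)-x$ is
$\Gamma$-invariant, so the $\Psi_{t,j}$ are the leaf maps of a function
$\varphi_{n+1}$ on $\T^2$. Each term of the minimum satisfies
\eqref{eq:regular} with constants $K+\theta$ and $(1+\theta)J$, hence
so does $\Psi$. By \eqref{eq:cap},
$-2\eps\le\varphi_{n+1}-\varphi_n\le7r\le504\,n^2\eps$. This gives (1)
and (4).

\subsubsection{Slow paths.}\label{sec:slow}
Given $t$ and $x_0$, apply Lemma \ref{lem:markers}(1) to
$(t,0,x_0+2R)$. We obtain a barrier whose lifespan contains $[0,L]$ and
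which satisfies
\begin{equation}\label{eq:ahead}
  d(t)=0,\qquad x_0<y_0,\qquad y_m\le x_0+cm+4R\quad(0\le m\le L).
\end{equation}
Its cap is increasing and sends $y_j$ to $y_{j+1}$. So the path of
$\varphi_{n+1}-\eps_{n+1}$ from $x_0$ has $x_m\le y_m$ for $m\le L$.
Repeating this every $L$ steps, and using $4R/L\le\theta/2$, we get for
all $m\ge0$
\[
  x_m-x_0\le cm+4R(1+m/L)\le a_{n+1}m+S_{n+1}.
\]
This is the first half of (2).

\subsubsection{Encounters.}
Consider a height $t$ and any sequence $(x_j)_{j\ge0}$, with steps of
size at most $C$, such that
\begin{equation}\label{eq:super}
  x_{j+1}\ge\Psi_{t,j}(x_j)-\eps .
\end{equation}
For a barrier with $d(t)<r$, put $u_j=x_j-y_j$. The \emph{encounter}
with this barrier is the set of times $j\ge0$ in its lifespan for which
$-r\le u_j<r$.

If $\abs u\le r$, then \eqref{eq:near} holds at $x=y_j+u$, so no other
cap affects the value $\Psi_{t,j}(y_j+u)$. Also
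\[
  \Phi_{t,j}(y_j+u)\ge y_{j+1}-2\eps-3r-d(t)\ge y_{j+1}-5r .
\]
Since $\Psi_{t,j}$ is increasing, it follows that throughout the
lifespan
\begin{equation}\label{eq:kink}
  \Psi_{t,j}(y_j+u)-y_{j+1}\ge\min\{2r,\sigma_2(u)\}
  \qquad\text{for all }u\ge-r .
\end{equation}
We deduce three facts.
\begin{itemize}
\item[(a)] Each encounter is an interval of times. Indeed, by
  \eqref{eq:super} and \eqref{eq:kink}, each of the conditions
  $u_j\ge-r$ and $u_j\ge r$ persists until the end of the lifespan.
\item[(b)] Distinct encounters are at least $\Delta/C$ steps apart.
  Indeed, by Lemma \ref{lem:markers}(2), either the lifespans are more
  than $L$ apart or the axes are more than $\Delta$ apart.
\item[(c)] During $m$ consecutive steps outside all encounters, the
  sequence advances by at least $b_nm-S$. Indeed, at those times
  \eqref{eq:cap} gives $\Psi_{t,j}(x_j)\ge\Phi_{t,j}(x_j)+2\eps$, so
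  that $x_{j+1}\ge\Phi_{t,j}(x_j)+\eps$, and we can use (2) for
  $\varphi_n$.
\end{itemize}

\subsubsection{Fast paths.}
Suppose that every encounter has length at most $4T$. By (b), the first
$m$ steps meet at most $1+Cm/\Delta$ encounters. Since
$T/\Delta=1/(Bn^2)$, (c) gives
\begin{equation}\label{eq:fast}
  x_m-x_0\ge b_nm-CT(1+m/\Delta)\ge b_{n+1}m-R .
\end{equation}

For a path of $\varphi_{n+1}+\eps_{n+1}$, \eqref{eq:kink} gives
$u_{j+1}\ge\sigma_2(u_j)+\eps_{n+1}$ during an encounter. Let
$p=\lceil\log_2(r/\eps_{n+1})\rceil$. The distance to the barrier is at
least halved at each step while $u_j<0$, so $u_j\ge0$ after $p$ steps.
One step later $u_j\ge\eps_{n+1}$, and from then on $u_j$ at least
doubles until it reaches $r$. Thus each encounter has length at most
$2p+1\le4T$, and \eqref{eq:fast} proves the second half of (2).

\subsubsection{Paths of nearby functions.}
Let $(x_j)$ be as in (3). It satisfies \eqref{eq:super}, because
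$\eps_{n+1}^{1/2}=e^{-T/2}\le\eps$. Over any part of an encounter,
$x_j-cj$ decreases by at most $CW$. Between two consecutive encounters
it increases, by (b) and (c), by at least $\Delta/(Cn)-S$, which
exceeds that loss. Therefore
\[
  x_m-x_0\ge cm-CW\ge a_nm-S_{n+1}.
\]

We claim that some encounter has length at least $nm_*=12n^3S$. Suppose
not. Then \eqref{eq:fast} holds. Take the barrier of \eqref{eq:ahead}.
Since $b_{n+1}-c\ge1/n$, there is a first time $j\le5nR+1$ with
$u_j>0$. The cap of this barrier gives
\[
  u_{i+1}\le3\max(u_i,0)+e^{-T/2}\qquad(0\le i\le L).
\]
As $B$ is large, we have $j+nm_*\le L$ and
\[
  u_{j+i}\le3^{i+1}e^{-T/2}<e^{-S}\le r\qquad(0\le i\le nm_*).
\]
The condition $u_i\ge-r$ persists, so all these times belong to one
encounter. This contradiction proves the claim.

During an encounter, $P(t,j,x_j)$ is within $CA\eps$ of
$P(t_*,j,y_j)$. So the claim gives the density statement in (3), with
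$\eta_n=2\eta_n'+CA_n\eps_n\to0$. The induction is complete.\qed

\section{Resonances and regularity}

In this section we prove Theorem B(2). We assume that $\Lambda$ is not
a Brjuno line, that $F$ is minimal, and that $f$ and $f^{-1}$ are
$K$-Lipschitz with $K\ge2$. We also assume that $\rho(f)$ is the
segment of $\Lambda$ over $[a,b]$, with $a<b$. In \S\ref{sec:arith} we
select a sequence of near resonances and define the set $E$. In
\S\ref{sec:link} we compare the heights of slow and fast orbits, and in
\S\ref{sec:end} we combine the two.

\subsection{Arithmetic lemmas.}\label{sec:arith}
For $w=(m,k)\in\Z^2\setminus\{0\}$, write $\abs w=\max(\abs m,\abs k)$,
$\delta(w)=\norm{m\alpha+k\omega}_\T$, and
\[
  \beta(w)=\min\Bigl\{1,\ \frac{\log(1/\delta(w))}{\abs w}\Bigr\}.
\]

\begin{lemma}\label{lem:resonances}
There is a sequence $(w_i)$ such that $\abs{w_{i+1}}\ge\abs{w_i}^3>1$,
$\log(1/\delta(w_i))\ge\abs{w_i}^{1/2}$, and
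$\sum\beta(w_i)=\infty$.
\end{lemma}

\begin{proof}
The sequence $\lambda_k=\log(1/\delta_\Lambda(2^k))$ is nondecreasing
and unbounded. Group the indices $k$ according to the integer $s$ with
$2^s\le\lambda_k<2^{s+1}$. The first index of a group contributes at
least a quarter of the sum of $2^{-k}\lambda_k$ over the group, so the
series diverges along the first indices. It still diverges if we
discard those with $\lambda_k<2^{k/2}$, and then keep a suitable
residue class of $s$ modulo $4$. For each remaining $k\ge1$, choose $w$
with $2^{k-1}<\abs w\le2^k$ and $\delta(w)=\delta_\Lambda(2^k)$. We
obtain a sequence with the last two properties of the statement, in
which $\abs{w_i}$ increases and $\delta(w_{i+1})\le\delta(w_i)^8$.

Let $w,w',w''$ be consecutive terms. We claim that
$6\abs{w''}^2\delta(w)\ge1$. Suppose not, and let
$\xi,\xi',\xi''\in(-1/2,1/2)$ be the corresponding values of
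$m\alpha+k\omega$ modulo $1$. The number
\[
  \xi\det(w',w'')+\xi'\det(w'',w)+\xi''\det(w,w')
\]
is an integer of modulus less than $1$, so it vanishes. Its last two
terms add up to less than $\abs\xi$ in modulus, so $\det(w',w'')=0$.
Thus $pw'=qw''$ for some integers with
$0<\abs q<\abs p\le\abs{w''}$. But then $p\xi'-q\xi''$ is a nonzero
integer of modulus less than $1$, which is absurd.

The claim gives $6\abs{w_{i+2}}^2\ge\exp(\abs{w_i}^{1/2})$. It remains
to keep the even or the odd terms, and to discard finitely many.
\end{proof}

\begin{lemma}\label{lem:dirichlet}
For each $w=(m,k)\ne0$ there is $(\alpha',\omega')\in\Q^2$, with least
common denominator $q$, such that $m\alpha'+k\omega'\in\Z$ and
\[
  q\max(\abs{\alpha-\alpha'},\abs{\omega-\omega'})
  \le2\abs w\,\delta(w)^{1/2}.
\]
\end{lemma}

\begin{proof}
By symmetry, assume $\abs k\ge\abs m$. Put $\delta=\delta(w)$, and let
$p$ be the integer nearest to $m\alpha+k\omega$. Dirichlet's theorem
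gives a fraction $\alpha'$ with denominator $s\le\delta^{-1/2}$ and
$\abs{\alpha-\alpha'}\le\delta^{1/2}/s$. Let
$\omega'=(p-m\alpha')/k$. Then $q\le s\abs k$ and
$\abs{\omega-\omega'}\le\delta+\delta^{1/2}/s\le2\delta^{1/2}/s$.
\end{proof}

To each $w_i$ we attach such a pair $(\alpha',\omega')$ and the nonzero
linear form
\[
  e_i(n,x)=(\alpha-\alpha')n+(\omega-\omega')x .
\]
Let $\abs{e_i}$ be the largest modulus of its coefficients. By
compactness, there is a pair of lines through the origin such that, for
every neighborhood of this pair, the series $\sum\beta(w_i)$ diverges
over the indices for which $(\R w_i,\ker e_i)$ lies in the
neighborhood. Define $E$ to be the set of points
$(u,\alpha+\omega u)$ such that $\R(1,u)$ is one of these two lines.
It has at most two points, and its definition involves only $\Lambda$.

We assume from now on, for a contradiction, that neither endpoint of
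$\rho(f)$ is in $E$. After passing to a subsequence that still
satisfies Lemma \ref{lem:resonances}, there is $\kappa>0$ such that all
$w_i=(m_i,k_i)$ satisfy
\begin{equation}\label{eq:transverse}
  \abs{k_i-um_i}\ge\kappa\abs{w_i}\quad\text{and}\quad
  \abs{e_i(1,u)}\ge\kappa\abs{e_i}\qquad\text{for }u\in\{a,b\}.
\end{equation}

\subsection{Heights and linking.}\label{sec:link}
Let $\ell(x,y)=y-\omega x$.

\begin{lemma}\label{lem:height}
There is a continuous $H\colon\R^2\to\R$ such that $H-\ell$ is
periodic and $H\circ f=H+\alpha$. The sets $U_t=\{H>t\}$ and
$U_t'=\{H<t\}$ are connected for every $t$.
\end{lemma}

\begin{proof}
By Theorem \ref{th:kocsard}, the periodic function
$\ell\circ f-\ell-\alpha$ has bounded Birkhoff sums, so $H$ exists by
\S\ref{sec:facts}. Let $H^*(z)\le H(z)$ be the supremum of those $t$
for which $z$ lies in the component of $U_t$ that contains a half-plane
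$\{\ell>\mathrm{const}\}$. The function $H-H^*$ is periodic,
$f$-invariant and upper semicontinuous, so it is constant by
minimality. If $z$ minimizes $H-\ell$, then $H\ge H(z)$ on the vertical
ray above $z$, so $H^*(z)=H(z)$. Hence $H^*=H$, and $U_t$ is connected.
The argument for $U_t'$ is the same.
\end{proof}

Fix $M\ge\norm{H-\ell}$ and $V\ge\max(1,\norm{\pr_1(f-\mathrm{id})})$,
and put $\gamma=(b-a)/10$. From now on, constants $C$ may depend on $f$
and $\kappa$.

\begin{definition}
A point $z\in\R^2$ is \emph{$T$-slow} if
$\abs{\pr_1(f^n(z)-z)-na}\le\gamma\abs n$ for all $n\in\Z$ with
$\abs n\ge T$. It is \emph{$T$-fast} if the same holds with $b$ in
place of $a$.
\end{definition}

\begin{lemma}\label{lem:threshold}
For every large integer $T$ there is a set $\mathcal E_T\subset\R$ of
at most $K^{5T}$ points with the following property. If $z$ is
$T$-slow, $z'$ is $T$-fast, and both lie in
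$\Omega=\{\abs{\pr_1}\le3V,\ \abs H\le2\}$, then the closed interval
with endpoints $H(z)$ and $H(z')$ meets $\mathcal E_T$.
\end{lemma}

\begin{proof}
We measure arguments of vectors in the coordinates $(\pr_1,\ell)$, and
write $z_n=f^n(z)$. Since $f-\mathrm{id}$ is bounded, the angle
$\arg(z_1-z_1')-\arg(z-z')$ has a continuous real determination
$\tw(z,z')$ on $\{z\ne z'\}$ which tends to $0$ as
$\abs{z-z'}\to\infty$. It is symmetric in $z$ and $z'$. Put
\[
  \tw_T(z,z')=\sum_{n=-T}^{T-1}\tw(z_n,z_n').
\]
Let $z,z'$ be as in the statement. If $T$ is large, then for
$\abs n\ge T$ the number $\pr_1(z_n-z_n')$ has the sign of $-n$ and
modulus at least $7\gamma\abs n$.

\emph{Claim: if $H(z)\ne H(z')$, then $\tw_T(z,z')$ has the sign of
$H(z)-H(z')$.}

Suppose first that $H(z)>t>H(z')$. The open sets $U_t$ and $U_t'$ are
disjoint, connected and unbounded, so a loop in either one has winding
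number zero around the points of the other. Hence $\arg(p-p')$ has a
continuous determination $\Theta_t$ on $U_t\times U_t'$. We normalize
it to lie in $(0,\pi)$ on $\{\ell>t+M\}\times\{\ell<t-M\}$. Then
\[
  \Theta_{t+\alpha}(f(p),f(p'))=\Theta_t(p,p')+\tw(p,p').
\]
Indeed, both sides are continuous and agree modulo $2\pi$, and both are
close to $\pi/2$ when $p$ is very high and $p'$ is very low on the same
vertical line. So the numbers $\vartheta_n=\Theta_{t+n\alpha}(z_n,z_n')$
satisfy $\tw_T(z,z')=\vartheta_T-\vartheta_{-T}$.

Let $s=\min(H(z)-t,\,t-H(z'))$. By Lemma \ref{lem:height} and the
compactness of $\T^2$, there is $d$ such that every point $p$ can be
joined to $\{\ell>H(p)+M\}$ inside $U_{H(p)-s}$, and to
$\{\ell<H(p)-M\}$ inside $U'_{H(p)+s}$, by arcs of diameter at most
$d$. Move $z_n$ along an arc of the first kind and $z_n'$ along an arc
of the second. If $\abs n$ is large enough, the first coordinate of
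their difference keeps its sign. By the normalization,
\[
  \vartheta_n\in\Bigl(-\frac\pi2,\frac\pi2\Bigr)\ \text{ for }n\ll0,
  \qquad
  \vartheta_n\in\Bigl(\frac\pi2,\frac{3\pi}2\Bigr)\ \text{ for }n\gg0 .
\]
On each of the ranges $n\le-T$ and $n\ge T$, the sign of
$\cos\vartheta_n$ is constant and consecutive values of $\vartheta_n$
differ by less than $\pi$. So the two inclusions hold at $n=-T$ and
$n=T$ respectively, and $\tw_T(z,z')>0$. If $H(z)<H(z')$, the same
argument applies to the pair $(z',z)$ with the two intervals exchanged.
This proves the claim.

Now cover $\Omega$ by $CK^{2T}$ squares of diameter $K^{-T}$. Let
$D,D'$ be two of them, containing respectively a $T$-slow and a
$T$-fast point of $\Omega$. Their images under $f^{\pm T}$ have
diameter at most $1$, so
\[
  \pr_1(p_{-T}-p_{-T}')>0>\pr_1(p_T-p_T')
  \qquad\text{for all }(p,p')\in D\times D'.
\]
Thus $\tw_T$ is defined and nonzero on $D\times D'$, and has constant
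sign there. By the claim, some real number weakly separates the heights
of the $T$-slow points of $D\cap\Omega$ from the heights of the
$T$-fast points of $D'\cap\Omega$. We take one such number for each
pair $(D,D')$.
\end{proof}

\subsection{Proof of Theorem B(2).}\label{sec:end}
Let $\mu_a$ and $\mu_b$ be ergodic probabilities whose rotation vectors
are the endpoints of $\rho(f)$. Take a term $w=w_i$ with $i$ large, and
drop the index. Write $\delta=\delta(w)$ and $\zeta=\delta^{1/3}$, and
put
\[
  N=(\lceil V/\gamma\rceil+2)\abs w,\qquad
  T=\floor{\frac{\beta(w)\abs w}{30\log K}},\qquad
  \tau=\floor{\frac{\gamma T}{8V}} .
\]
Then $\abs w^{1/2}/C\le\tau\le T\le N$, $\tau/N\ge\beta(w)/C$ and
$K^{5T}\le\delta^{-1/6}$. Recall also that $\abs w\le(\log\delta)^2$.

Let $G_a\subset\T^2$ be the projection of the set of points $z$ such
that $f^j(z)$ is $T$-slow for all $\abs j\le2N$. Let $Y_a$ be the
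$\zeta$-neighborhood in $\R/\Z$ of
\[
  \{H(z)\bmod1:\ \abs{\pr_1z}\le4V\abs w,\ \
  f^j(z)\text{ is $T$-slow for all }\abs j\le N\}.
\]
Define $G_b$ and $Y_b$ in the same way with $T$-fast points.

\subsubsection{The sets $Y_a$ and $Y_b$ are almost disjoint.}
Let $s\in Y_a\cap Y_b$, and let $z,z'$ be points given by the two
definitions. After a vertical integer translation,
$\abs{H(z)-H(z')}\le2\zeta$. Since $\gamma N>V\abs w$, the number
$\pr_1(f^j(z')-f^j(z))$ is negative for $j=-N$ and positive for $j=N$.
So its modulus is at most $2V$ for some $\abs j\le N$. An integer
translation with first coordinate $-k$, where $\abs k\le CN$, brings
$f^j(z)$ and $f^j(z')$ into $\Omega$. By Lemma \ref{lem:threshold},
$s+j\alpha+k\omega$ is within $3\zeta$ of $\mathcal E_T$ modulo $1$.
Hence
\begin{equation}\label{eq:disjoint}
  \Leb(Y_a\cap Y_b)\le CN^2K^{5T}\zeta\le C\abs w^2\delta^{1/6}
  \xrightarrow[i\to\infty]{}0 .
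\end{equation}

\subsubsection{If $G_a$ is large, so is $Y_a$.}
Fix a small $\eta>0$. We show that, for large $i$,
\begin{equation}\label{eq:cover}
  \mu_a(G_a)\ge1-\eta^2\quad\Longrightarrow\quad\Leb(Y_a)\ge1-C\eta .
\end{equation}
Let $\alpha',\omega',q,e$ be the data attached to $w=(m,k)$ in
\S\ref{sec:arith}, and put $S=q\abs w$. Given $z$, write
$x_n=\pr_1f^n(z)$, and call the time $n$ \emph{bad} if
$\pi(f^n(z))\notin G_a$. Divide the times $n\ge0$ into consecutive
blocks of length $S$. Call a block \emph{good} if it contains at most
$\eta S$ bad times and the mean speed of $(x_n)$ over it is within
$\kappa/2$ of $a$. By Markov's inequality and the ergodic theorem, for
large $i$ the first block is good with $\mu_a$-probability at least
$1-2\eta$. By the ergodic theorem for $F^S$, we can fix $z$ such that
$x_n/n\to a$ and the good blocks have density at least $1-2\eta$. To
each block we associate the polygonal arc through its points
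$(n,x_n)$, ending at the first point of the next block.

The homomorphism
\[
  \chi\colon\Z^2\to\tfrac1q\Z/\Z,\qquad
  \chi(g_1,g_2)=g_1\alpha'+g_2\omega',
\]
is onto, and $\chi(w)=0$. Let $\iota(n,x)=(kn-mx)/\abs w$. Then
$\iota(\Z^2)=h_0\Z$ and $\iota(\ker\chi)=h_1\Z$, with $0<h_0\le1$ and
$0<h_1\le q$. The lines on which $\iota$ takes a value in $h_0\Z$ fall
into $h_1/h_0$ classes modulo $h_1$. Each fiber of $\chi$ lies in the
lines of one class, and contains an arithmetic progression of step $w$
in each of them. All classes carry the same number of fibers.

By \eqref{eq:transverse}, $\iota$ changes by at least $\kappa S/2$
along the arc of a good block. So the arc meets at least
$\kappa S/(4h_1)$ lines of each class. A single step meets at most
$(V+2)/h_0$ lines. Therefore all classes, except for a proportion at
most $4(V+2)\eta/\kappa$, are met during a step from $n$ to $n+1$ with
$n$ not bad.

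Let $\chi^{-1}(\xi)$ be a fiber in such a class. It contains a point
$g=(g_1,g_2)$ within $\abs w$ of that step, in the maximum norm. Then
$\abs{g_1-n}\le\abs w+1\le N$ and $\abs{x_{g_1}-g_2}\le4V\abs w$. So
$f^{g_1}(z)-(g_2,0)$ is one of the points in the definition of $Y_a$.
Its height is
\[
  H(z)+g_1\alpha+g_2\omega\equiv H(z)+\xi+e(g)\pmod1 .
\]
By Lemma \ref{lem:dirichlet}, the oscillation of $e$ on the
$\abs w$-neighborhood of the arc is at most
$CS\abs e\le C\abs w^2\delta^{1/2}<\zeta$. Consequently, the function
\[
  \nu(u)=\frac1q\,\#\bigl\{\xi\in\tfrac1q\Z/\Z:\ H(z)+\xi+u\in Y_a\bigr\}
\]
is at least $1-C\eta$ at every value $u$ taken by $e$ on the arc of a
good block.

The values of $e$ on the arc of any block fill an interval of length at
most $(V+1)S\abs e$. By \eqref{eq:transverse}, for large $p$ the first
$p$ of these intervals cover an interval $I_p$ of length
$\kappa pS\abs e/2$. The blocks that are not good account for a
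proportion at most $C\eta$ of $I_p$. So the mean of $\nu$ over $I_p$ is
at least $1-C\eta$. As $p\to\infty$, this mean tends to $\Leb(Y_a)$.
This proves \eqref{eq:cover}, and the same holds with $b$ in place of
$a$.

We now fix $\eta$ so that $C\eta<1/3$ in \eqref{eq:cover}. By
\eqref{eq:disjoint}, for all large $i$,
\begin{equation}\label{eq:defect}
  \mu_a(G_a)<1-\eta^2\quad\text{or}\quad\mu_b(G_b)<1-\eta^2 .
\end{equation}

\subsubsection{The cost of one resonance.}
Let $v_n=\pr_1(f^n-\mathrm{id})/n$, the $n$-th Birkhoff average of
$v_1$. By the ergodic theorem, with $\mu_a$-probability tending to $1$
as $i\to\infty$, the sequence $x_n=\pr_1f^n(z)$ satisfies
\begin{equation}\label{eq:typical}
  \abs{x_n-x_0-na}\le\frac\gamma{40}\max(\abs n,N)
  \qquad\text{for all }n\in\Z .
\end{equation}
Suppose that, in addition,
\begin{equation}\label{eq:grid}
  \abs{v_\tau(f^j(z))-v_N(f^j(z))}\le\gamma/4
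  \qquad\text{for all }j\in\tau\Z\cap[-4N,4N].
\end{equation}
We check that $\pi(z)\in G_a$, that is,
$\abs{x_{j+n}-x_j-na}\le\gamma\abs n$ for $\abs j\le2N$ and
$\abs n\ge T$. For $\abs n\ge N$ this follows from \eqref{eq:typical}.
Next, \eqref{eq:typical} gives $\abs{v_N(f^j(z))-a}\le\gamma/4$ for
$\abs j\le4N$, so the values of $v_\tau$ in \eqref{eq:grid} are within
$\gamma/2$ of $a$. For $T\le\abs n\le N$, cutting the time interval at
the multiples of $\tau$ bounds the error by
$\gamma\abs n/2+4V\tau\le\gamma\abs n$, as required.

Applying Chebyshev's inequality to each condition in \eqref{eq:grid},
we obtain
\[
  1-\mu_a(G_a)\le o(1)+C\,\frac N\tau\,\norm{v_\tau-v_N}^2_{L^2(\mu_a)},
\]
and likewise for $b$. Put $\mu=(\mu_a+\mu_b)/2$ and restore the index.
By \eqref{eq:defect}, for all large $i$,
\begin{equation}\label{eq:cost}
  \beta(w_i)\le C\norm{v_{\tau_i}-v_{N_i}}^2_{L^2(\mu)} .
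\end{equation}

\subsubsection{Summing the costs.}
The right-hand side of \eqref{eq:cost} is summable. This is a case of
the square function inequality for ergodic averages (see \cite{JOR}),
and we recall the argument. By Lemma \ref{lem:resonances},
$\tau_{i+1}\ge2N_i$ for large $i$. For $0<\abs s\le\pi$, the functions
$m_n(s)=\frac1n\sum_{j=0}^{n-1}\exp(\sqrt{-1}\,js)$ satisfy
\[
  \abs{m_{\tau_i}(s)-m_{N_i}(s)}
  \le C\min\Bigl\{1,\ N_i\abs s,\ \frac1{\tau_i\abs s}\Bigr\}.
\]
Among large indices, at most one has $\tau_i\le1/\abs s\le N_i$, and
the bounds decay geometrically on either side of the scale $1/\abs s$.
So $\sum_i\abs{m_{\tau_i}-m_{N_i}}^2$ is a bounded function. The
spectral theorem for $g\mapsto g\circ F$ on $L^2(\mu)$ then gives
\[
  \sum_i\norm{v_{\tau_i}-v_{N_i}}^2_{L^2(\mu)}<\infty .
\]
By \eqref{eq:cost}, $\sum\beta(w_i)<\infty$, contrary to Lemma
\ref{lem:resonances}. Hence $\rho(f)$ has an endpoint in $E$.\qed

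\end{document}
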